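# Boundary Green's functions of SLE$_\kappa(\rho)$ curves and bubbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\kappa>0$ and $\rho\in((-2)\vee(\frac\kappa2-4),\frac\kappa2-2)$, the boundary trace of an SLE$_\kappa(\rho)$ curve carries a Minkowski content measure. For all $(\kappa,\rho)$ in an explicit set of full measure, we compute every moment density of this measure, and do the same for the unrooted SLE$_\kappa(\rho)$ bubble when $\kappa<8$. At every configuration of points, the answer is an absolutely convergent sum of Virasoro conformal blocks with explicit spectrum and structure constants. In particular, SLE$_\kappa(\rho)$ bubbles give a two-parameter family of solutions of the crossing equation with central charge $c<1$. For irrational $\kappa$ and a dense set of $\rho$, we also express the densities as finite-dimensional integrals.

## 1 Introduction

SLE$_\kappa$ is expected to be governed by a conformal field theory of central charge $c=1-\frac{3(4-\kappa)^2}{2\kappa}$. To solve such a theory by the conformal bootstrap is to find its spectrum and structure constants, and to recover all correlation functions as convergent sums of conformal blocks. We carry this out for the points at which SLE$_\kappa(\rho)$ touches the boundary.

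Zhan [Z1] constructed the Minkowski content measure on these points. In [Z2] he constructed the SLE$_\kappa(\rho)$ bubble measures and decomposed both curves and bubbles along that measure. We call the density of its $n$-th moment measure the $n$-point Green's function. The one-point function of the curve and the two-point function of the unrooted bubble are products of powers [Z1, Z2].

More is known when $\rho=0$. The two-point function of the curve is hypergeometric [SZ, L]. The $n$-point functions exist [FZ], and Coulomb gas formulas for them were proposed in [JJK]. Cai [C] determined the four-point function of the bubble from a third-order differential equation. These formulas use the fact that a touching point has a degenerate conformal weight when $\rho=0$, which is false for generic $\rho$. In other directions, double gamma formulas for conformal derivative moments of SLE$_\kappa(\rho)$ were obtained in [AHS], and the bootstrap for conformal loop ensembles is the subject of [CB].

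Our main result is Theorem 3.1. Let $h(a)=\frac{a(a+4-\kappa)}{4\kappa}$. For every $n$, the Green's function is a sum of conformal blocks with intermediate weights
$$h(\rho+2+4k)\ \text{ for the curve},\qquad h(2\rho+4+4k+\kappa l)\ \text{ for the bubble},\qquad k,l\in\mathbb Z_{\ge0},$$
and the coefficients are products of sines and double gamma functions. Corollary 3.2 gives the three-point constant and the crossing symmetry for the bubble. The doubly indexed spectrum is one of the four quadrants of the spectrum recently proposed in the physics literature for boundary Liouville theory with $c\le1$ [BGPT].

The proof starts from the values $2\rho+4=4N-\kappa M$ with $N,M\in\mathbb Z_{\ge 0}$, which are dense when $\kappa$ is irrational. For these values we identify the Green's functions with Dotsenko–Fateev integrals [DF] (Theorem 6.1). The choice of contours is essential: $M$ screening contours join each pair of consecutive points, and $N$ contours of the other kind separate the pair. The block expansion of these integrals turns out to depend on $(N,M)$ only through $\rho$, up to normalization, and so we can pass to the limit.

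Section 2 collects the results we quote. Section 3 states the formula and proves that the series converges. Section 4 contains the probabilistic arguments, Section 5 studies the integrals, and Section 6 completes the proofs. The main symbols are introduced as follows.

- Section 2: $b,h,\alpha,\beta,\mathcal M,G_1,m_n^{w,v},\mathbb P^u,[x]_\omega,D,\Omega,\mathcal F$.
- Section 3: $\rho',A,Q_e,T,U,S_n,S_n^*,\Omega_*,\mathcal D$.
- Section 4: $J,\varphi,\Lambda$.
- Section 5: $\Psi,A_I,B,K$.

## 2 Preliminary

### 2.1 Minkowski content

We always assume $\kappa>0$ and $(-2)\vee(\frac\kappa2-4)<\rho<\frac\kappa2-2$. Put
$$h(a)=\frac{a(a+4-\kappa)}{4\kappa},\qquad b=2\rho+4,\qquad \alpha=h(b)\in(0,1),\qquad \beta=\frac{2\rho+8-\kappa}\kappa>0 .$$

Under $\mathbb P$, let $\eta$ be SLE$_\kappa(\rho)$ in $\mathbb H$ from $w$ to $\infty$ with force point $v\ge w$, where $v=w$ means $w^+$. Write $g_t,W_t,V_t$ for its Loewner maps, driving function and force point process. To the right of the hull, $g_t$ is increasing and convex, and $g_t'\le1$.

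Let $\mathcal M$ be the $(1-\alpha)$-dimensional Minkowski content measure of $\eta\cap(v,\infty)$, divided by the constant $C_{\kappa;\rho}$ of [Z2]. It is conformally covariant with exponent $1-\alpha$. Its mean density is [Z1]
$$G_1(w,v;u)=(u-v)^{-\alpha}\Big(\frac{u-v}{u-w}\Big)^{\beta}.$$
Let $m_n^{w,v}$ be the restriction of $\mathbb E[\mathcal M^{\otimes n}]$ to $\{v<u_1<\dots<u_n\}$. We use two results from [Z2, Section 4].

**(F1)** For measurable $H\ge0$,
$$\mathbb E\int H(\eta,u)\,\mathcal M(du)=\int G_1(w,v;u)\,\mathbb E^u[H(\eta,u)]\,du .$$
Under $\mathbb P^u$ the curve hits $u$ at a finite time $\tau$. Before $\tau$, the law $\mathbb P^u$ is $\mathbb P$ weighted by the local martingale $g_t'(u)^\alpha G_1(W_t,V_t;g_t(u))$. Equivalently, $\eta[0,\tau]$ is an SLE$_\kappa(\rho,\rho+2)$ from $w$ to $u$ with force points $v,\infty$. After $\tau$, the curve is an SLE$_\kappa(\rho)$ in the remaining domain with force point $u^+$.

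**(F2)** Let $\kappa<8$. The counterclockwise unrooted bubble measure $\widehat\mu$ is Möbius invariant. If two points $x,y$ are sampled from $\mathcal M^{\otimes2}$, they have density $C_{\kappa;\rho}^{-1}|x-y|^{-2\alpha}$. Given $x<y$, the trace of the bubble on $(x,y)$ is that of an SLE$_\kappa(\rho,\rho+2)$ from $x$ to $y$ with force points $x^+,x^-$.

### 2.2 Special functions

For $\omega\in\{4,\kappa\}$ let
$$[x]_\omega=2\sin\frac{\pi x}\omega,\qquad \gamma_\omega(x)=\frac{\omega^{x/\omega-1/2}}{\sqrt{2\pi}}\,\Gamma\Big(\frac x\omega\Big),$$
so that $\gamma_\omega(x)\gamma_\omega(\omega-x)[x]_\omega=1$. Let $D=1/\Gamma_2(\cdot\,|\,4,\kappa)$ be the reciprocal of Barnes' double gamma function. It is entire, and its zeros are $-4i-\kappa j$ with $i,j\ge0$. It satisfies
$$D(x+4)=\gamma_\kappa(x)D(x),\qquad D(x+\kappa)=\gamma_4(x)D(x),\tag{2.1}$$
and, as $\operatorname{Re}x\to+\infty$ with $\operatorname{Im}x$ bounded,
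$$\log D(x)=\frac{x^2(2\log x-3)}{16\kappa}+O(|x|\log|x|).\tag{2.2}$$
Define
$$\Omega(x,y,z)=\frac{D(4+x+y-z)\,D(4+x-y+z)\,D(4-x+y+z)\,D(8-\kappa+x+y+z)}{D(4)\,D(4+2x)\,D(4+2y)\,D(8-\kappa+2z)} .$$

### 2.3 Conformal blocks

Consider Verma modules of the Virasoro algebra with central charge $c$ and highest weights $h(Q_0),\dots,h(Q_r)$. Let $\Phi_j$ be the primary field of weight $h(a_j)$ from the $(j-1)$-th module to the $j$-th, with leading coefficient $1$. For $0<u_1<\dots<u_r$, the conformal block is
$$\mathcal F(Q_0,\dots,Q_r;a_1,\dots,a_r;u)=\langle h(Q_r)|\,\Phi_r(u_r)\cdots\Phi_1(u_1)\,|h(Q_0)\rangle .$$

For partitions $\lambda,\mu$, with $'$ denoting transposition, put
$$N_{\lambda\mu}(x)=\prod_{(i,j)\in\lambda}\big(x+4(\lambda_i-j+1)+\kappa(\mu'_j-i)\big)\prod_{(i,j)\in\mu}\big(x-4(\mu_i-j)-\kappa(\lambda'_j-i+1)\big).$$
Let $P_j=Q_j+2-\frac\kappa2$. The AGT formula, proved in [AFLT], is the identity of formal series
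$$\mathcal F=\prod_{j}u_j^{h(Q_j)-h(Q_{j-1})-h(a_j)}\prod_{i<j}\Big(1-\frac{u_i}{u_j}\Big)^{\frac{a_i(\kappa-4-a_j)}{2\kappa}}\sum_{\boldsymbol\lambda}Z_{\boldsymbol\lambda}\prod_{j=1}^{r-1}\Big(\frac{u_j}{u_{j+1}}\Big)^{|\lambda_j^+|+|\lambda_j^-|},\tag{2.3}$$
$$Z_{\boldsymbol\lambda}=\prod_{\sigma,\sigma'=\pm}\frac{\prod_{j=1}^rN_{\lambda_{j-1}^\sigma\lambda_j^{\sigma'}}(\sigma'P_j-\sigma P_{j-1}+a_j)}{\prod_{j=1}^{r-1}N_{\lambda_j^\sigma\lambda_j^{\sigma'}}(\sigma'P_j-\sigma P_j)} .$$
The sum is over partitions $\lambda_j^\pm$, $1\le j<r$, and $\lambda_0^\pm=\lambda_r^\pm=\emptyset$.

## 3 The Bootstrap Formula

### 3.1 The statement

We call $(\kappa,\rho)$ *generic* if, for some $c_0,\vartheta>0$ and all integers $i,j$,
$$|4i+\kappa j|\ge c_0(|i|+|j|)^{-\vartheta}\ \text{ when }(i,j)\ne(0,0),\qquad |4\rho+4i+\kappa j|\ge c_0(1+|i|+|j|)^{-\vartheta}.$$
By the Borel–Cantelli lemma, almost every pair is generic.

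Given a further parameter $\rho'$, let $A=\rho+2+\rho'$. For $e=(k,l)$ and $e'=(k',l')$ in $\mathbb Z_{\ge0}^2$, define $Q_e=A+4k+\kappa l$ and
$$T(e,e')=(-1)^{(k-k')(l-l')}\prod_{i=1}^{k'}[2\rho'+4(k+i)]_\kappa\prod_{i=0}^{l'-1}[2\rho'+\kappa(l+i)]_4,$$
$$U(e)=\prod_{i=1}^k\frac{[b+4i]_\kappa}{[4i]_\kappa\,[2A+4(k+i)]_\kappa}\ \prod_{i=0}^{l-1}\frac{[b+\kappa i]_4}{[\kappa(i+1)]_4\,[2A+\kappa(l-1+i)]_4}.$$
With $e_0=e_n=(0,0)$, set
$$S_n(u)=\sum_{e_1,\dots,e_{n-1}}\Big(\prod_{j=1}^n\Omega(Q_{e_{j-1}},b,Q_{e_j})\,T(e_{j-1},e_j)\,U(e_j)\Big)\,\mathcal F(Q_{e_0},\dots,Q_{e_n};b,\dots,b;u).\tag{3.1}$$
Finally, let $\Omega_*=\Omega(\frac b2,b,\frac b2)>0$.

**Theorem 3.1.** *Let $(\kappa,\rho)$ be generic and $\rho'\in\{0,\rho+2\}$. Let $\eta$ be an SLE$_\kappa(\rho,\rho')$ from $0$ to $\infty$ with force points $0^+,0^-$. For every $n\ge1$, the series (3.1) converges absolutely and locally uniformly on $\{0<u_1<\dots<u_n\}$. Its sum is real analytic, and on this set*
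$$\mathbb E[\mathcal M(du_1)\cdots\mathcal M(du_n)]=\Omega_*^{-n}\,S_n(u_1,\dots,u_n)\,du_1\cdots du_n .$$

The case $\rho'=0$ is chordal SLE$_\kappa(\rho)$. There the factor $[2\rho']_4$ vanishes, so only terms with all $l_j=0$ remain. The case $\rho'=\rho+2$ describes the bubble.

**Corollary 3.2.** *Let $(\kappa,\rho)$ be generic, $\kappa<8$ and $\rho'=\rho+2$. The Green's function of $\widehat\mu$ at $x_0<\dots<x_{n+1}$ is*
$$C_{\kappa;\rho}^{-1}\,\Omega_*^{-n}\,(x_{n+1}-x_0)^{-2\alpha}\prod_{j=1}^n\psi'(x_j)^\alpha\ S_n(\psi(x_1),\dots,\psi(x_n)),\qquad\psi(x)=\frac{x-x_0}{x_{n+1}-x}.$$
*In particular, the three-point function is*
$$C_{\kappa;\rho}^{-1}\,\frac{D(4+b)^2\,D(8-\kappa+b)\,D(8-\kappa+3b)}{D(4)\,D(4+2b)\,D(8-\kappa+2b)^2}\prod_{i<j}(x_j-x_i)^{-\alpha}.$$
*Moreover, the crossing equation $S_2(x,1)=S_2(1-x,1)$ holds for all $x\in(0,1)$.*

*Proof.* The formulas follow from Theorem 3.1 and (F2). By Möbius invariance, the four-point function is $\prod_{i\in\mathbb Z/4}|x_i-x_{i+1}|^{-\alpha}$ times a function of the cross-ratio $x$. This function is proportional to $(x(1-x))^\alpha S_2(x,1)$. A cyclic relabelling of the points replaces $x$ by $1-x$. ∎

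**Remark 3.3.** The series can have poles at non-generic parameters, and we do not assert (3.1) there. The chordal moment measures at such parameters are limits of generic ones, by Lemma 4.2.

As a check, put $\rho=\rho'=0$ and $n=2$ in the coefficients. Only $k=0,1$ survive, and the ratio of the second coefficient to the first is
$$\frac{\Gamma(16/\kappa-1)\,\Gamma(1-12/\kappa)}{\Gamma(12/\kappa-1)\,\Gamma(1-8/\kappa)}.$$
This is the ratio of the two Frobenius coefficients at $x=0$ of ${}_2F_1(1-\frac8\kappa,\frac4\kappa;\frac8\kappa;1-x)$, in agreement with [SZ, L].

### 3.2 Convergence of the series

We also need a variant $S_n^*(u_0,u_1,\dots,u_n)$. It is obtained from $S_{n+1}$ by replacing $Q_{e_0}$ with $\rho'$ and the first external charge $b$ with $b/2$, both in the block and in the first factor $\Omega$. Let
$$\mathcal D(c_0,\vartheta)=\{A\in\mathbb C:\ |2A+4i+\kappa j|\ge c_0(1+|i|+|j|)^{-\vartheta}\ \text{ for all }i,j\in\mathbb Z\}.$$

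Positive radii of convergence for sums like (2.3) are obtained in [FM, LF]. We need the whole polydisc, uniformly in the spectrum. As in Nekrasov–Okounkov [NO], we write each term as a quadratic energy of the profiles of the partitions.

**Lemma 3.4.** *Fix a generic $(\kappa,\rho_0)$, a value $A_0\in\{\rho_0+2,2\rho_0+4\}$, and $c_0,\vartheta>0$. Let $\rho$ be real and near $\rho_0$, and let $A\in\mathcal D(c_0,\vartheta)$ be near $A_0$. Insert (2.3) into $S_n$ or $S_n^*$, and divide by the leading monomial. For each $q<1$, the resulting series converges absolutely and uniformly in $\rho$, $A$ and $u_j/u_{j+1}\le q$. Its sum is real analytic in $u$.*

*Proof.* For a given term, let
$$\Theta=2+\sum_j\big((k_j+l_j)^2+|\lambda_j^+|+|\lambda_j^-|\big),\qquad \mathcal E=\sqrt\Theta\log\Theta .$$
Its monomial is $O(e^{-\delta\Theta})$, also for $u$ slightly complex. There are $e^{O(\sqrt R)}$ terms with $\Theta\le R$. So it suffices to bound each coefficient by $e^{O(\mathcal E)}$.

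The factors $T$ and $U$ contain $O(\sqrt\Theta)$ sines, and those in denominators are at least $\Theta^{-O(1)}$. They therefore obey this bound.

From now on we replace $P_j$ by its real part. Put $f(x)=x^2\log|x|$ and
$$X=\frac1{4\kappa}\sum_{j=1}^r\Big(f(P_{j-1}+P_j)+f(P_{j-1}-P_j)-\tfrac12f(2P_{j-1})-\tfrac12f(2P_j)\Big).$$
By (2.1), the ratio $D(x)/D(4+\kappa-x)$ is $[x]_\kappa$ times its value at $x+4$. Hence $|D(x)|\le e^{O(|x|)}|D(4+\kappa-x)|$ as $\operatorname{Re}x\to-\infty$. The denominators of $\Omega$ have arguments with positive real part. So (2.2) gives
$$\log\Big|\prod\Omega\Big|\le X+O(\mathcal E).$$
It remains to prove that $\log|Z_{\boldsymbol\lambda}|\le-X+O(\mathcal E)$.

Let $d(t)=4\sin(2t)\sin(\kappa t/2)$. Choose a smooth cutoff $\phi\ge0$ on $[0,\infty)$, equal to $1$ near $0$, and supported before the first positive zero of $d$. Then
$$L(x):=\int_0^\infty(1-\cos tx)\,\phi(t)\,\frac{dt}t=\log|x|+\text{const}+O(x^{-2}).$$
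The numerator and denominator of $Z_{\boldsymbol\lambda}$ have equally many linear factors $z$. We replace each $\log|z|$ by $L(\operatorname{Re}z)$.

This loses only $O(\mathcal E)$ in the upper bound. Indeed, each partition is covered by $O(\sqrt\Theta)$ rows and columns. Along one of these, the factors of $N_{\lambda\mu}$ are spaced at least $4\wedge\kappa$ apart. Finally, every factor in the denominator has modulus at least $\Theta^{-O(1)}$.

Let $\xi_\lambda(t)=1-d(t)\sum_{(i,j)\in\lambda}e^{\mathrm it(4j-\kappa i-2+\kappa/2)}$. The character formula for $N_{\lambda\mu}$ (see the proof of [NY, Theorem 2.11]) says that
$$\sum_{z\text{ a factor of }N_{\lambda\mu}(x)}e^{\mathrm itz}=e^{\mathrm it(x+2-\kappa/2)}\,\frac{1-\xi_\lambda\overline{\xi_\mu}}{d}.$$
Put $\chi_j=\sum_\sigma e^{-\mathrm i\sigma P_jt}\xi_{\lambda_j^\sigma}$ and $\chi_j^\circ=2\cos P_jt$, and define
$$\mathcal Q(\chi)=\sum_{j=1}^r\operatorname{Re}\big(e^{\mathrm it(a_j+2-\kappa/2)}\chi_{j-1}\overline{\chi_j}\big)-\cos\big((2-\tfrac\kappa2)t\big)\sum_{j=1}^{r-1}|\chi_j|^2-\frac{|\chi_0|^2+|\chi_r|^2}2 .$$
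There are $O(\Theta)$ factors, each of size $O(\Theta)$, so the range $t<\Theta^{-2}$ contributes $O(1)$. Therefore
$$\log|Z_{\boldsymbol\lambda}|\le\int_{\Theta^{-2}}^\infty\big(\mathcal Q(\chi)-\mathcal Q(\chi^\circ)\big)\frac{\phi(t)\,dt}{t\,d(t)}+O(\mathcal E).$$

The function $\xi_\lambda$ is the Fourier transform of the alternating sum of unit masses at the corners of $\lambda$, placed at $4j-\kappa i$. The distribution function of this measure differs from $\mathbf 1_{[0,\infty)}$ by at most $1$, on a set of length $O(\sqrt{|\lambda|})$. Plancherel's theorem gives $\int|\xi_\lambda-1|^2t^{-2}dt=O(\sqrt{|\lambda|})$. Also, the inequality $|xy|\le(|x|^2+|y|^2)/2$ gives $\mathcal Q(\chi)\le Ct^2\sum|\chi_j|^2$. So the contribution of $\mathcal Q(\chi)$ is bounded above by $O(\sqrt\Theta)$.

For the other term, $\mathcal Q(\chi^\circ)=-2\sum_j(\cos P_{j-1}t-\cos P_jt)^2+O(t^2)$. Up to $O(\log\Theta)$, its integral is
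$$-\sum_j\int_0^\infty\frac{(\cos P_{j-1}t-\cos P_jt)^2}{2\kappa t^3}\,dt=X .\qquad∎$$

## 4 A Characterization of the Green's Functions

### 4.1 A radial Bessel process

Fix $w\le v<u$ and work under $\mathbb P^u$. Let $x=g_t(u)-W_t$, $z=V_t-W_t$ and $J=1-z/x\in(0,1]$. Define a new time $s$ by
$$\frac{g_t(u)-V_t}{g_t'(u)}=(u-v)e^{-s}.$$
By Koebe's theorem, $s\to\infty$ as $t\uparrow\tau$. Since $dW=\sqrt\kappa\,dB+(\kappa\beta/x-\rho/z)\,dt$, Itô's formula gives $ds=2J\,dt/(xz)$ and
$$dJ=\tfrac12\big(\rho+4-(2\rho+6)J\big)ds+\sqrt{\kappa J(1-J)/2}\;d\widetilde B.\tag{4.1}$$
This is a rescaled radial Bessel process of the kind used in [Z1, Z2].

For $y>u$, the difference $Y=g_t(y)-g_t(u)$ satisfies
$$d\log Y=-\frac{1-J}J\,\frac x{x+Y}\,ds,\qquad x_s=\frac{u-v}{J_s}\exp\Big(-\int_0^s\frac{dr}{J_r}\Big).\tag{4.2}$$
Its limit is $\varphi(y):=g_\tau(y)-W_\tau$. Put $\Lambda(y)=\log\frac{y-u}{\varphi(y)}\ge0$.

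**Lemma 4.1.**

(i) *If $0<p<\beta$, then $\sup_s\mathbb E^u[J_s^{-p}]<\infty$, and $\sup_{s\le S}J_s^{-p}$ is integrable for each $S$.*

(ii) *$\Lambda(y)$ has moments of all orders, and $\mathbb E^u[\log(Y_S/Y_\infty)]\to0$ as $S\to\infty$.*

*The estimates are uniform when $J_0$ and $\frac{y-u}{u-v}$ are bounded below and $(\kappa,\rho)$ varies in a small neighborhood.*

*Proof.* By (4.1), the drift of $J^{-p}$ is $-\frac{\kappa p}4(\beta-p)J^{-p-1}+O(J^{-p})$. This is at most $C-\delta J^{-p-1}$, which proves the first claim. It also shows that
$$e^{-ps}(J_s^{-p}+C/p)+\delta R_s,\qquad R_s:=\int_0^se^{-pr}J_r^{-p-1}dr,$$
is a positive supermartingale. Since $p<\beta$ is arbitrary, the maximal inequality shows that $\sup_se^{-s}/J_s$ has all moments of order less than $\beta$. This completes (i).

Moreover, $\mathbb E^u[R_\infty-R_s\mid\mathcal F_s]\le C(e^{-s}/J_s)^p$. By the Garsia–Neveu inequality, $R_\infty\in L^q$ when $q\ge 1$ and $pq<\beta$.

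Convexity gives $Y\ge(y-u)g_t'(u)$, so
$$\frac x{x+Y}\le1\wedge\frac{Ce^{-s}}J\le C\Big(\frac{e^{-s}}J\Big)^p\qquad(p\le1).$$
Thus $\log(Y_S/Y_\infty)\le C(R_\infty-R_S)$. Taking $p$ small gives (ii). ∎

### 4.2 Continuity in the parameters

By (F1) and conformal covariance,
$$m_n^{w,v}(f)=\int G_1(w,v;u)\,\mathbb E^u\big[m_{n-1}^{0,0}(f^u)\big]\,du,\tag{4.3}$$
where
$$f^u(y_2,\dots,y_n)=f\big(u,\varphi^{-1}(y_2),\dots,\varphi^{-1}(y_n)\big)\prod_{j\ge2}(\varphi^{-1})'(y_j)^{1-\alpha}.$$

**Lemma 4.2.** *If $f$ is continuous with compact support in $\{0<u_1<\dots<u_n\}$, then $m_n^{0,0}(f)$ is finite and continuous in $(\kappa,\rho)$.*

*Proof.* Fix $\delta>0$. Consider boxes $\prod_j[x_j,x_j']$ with $x_j'\le2x_j$ and $x_{j+1}\ge(1+\delta)x_j'$. We first show by induction that their $m_n^{0,0}$-mass is at most $C\prod x_j^{1-\alpha}$, locally uniformly in $(\kappa,\rho)$. The case $n=1$ is clear.

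Let $f$ be the indicator of such a box and $u\in[x_1,x_1']$. Cut each $\varphi([x_j,x_j'])$, $j\ge2$, at the powers of $2$. This gives at most $C(1+\Lambda(x_j))$ pieces. Since $\varphi$ is convex and $\varphi(u^+)=0$, products of pieces are boxes of the same kind. On a piece with left end $y$, concavity gives $y\,(\varphi^{-1})'\le\varphi^{-1}(y)-u\le2x_j$. Hence
$$m_{n-1}^{0,0}(f^u)\le C\prod_{j\ge2}x_j^{1-\alpha}\big(1+\Lambda(x_j)\big).\tag{4.4}$$
Now (4.3) and Lemma 4.1 close the induction.

Next take a convergent sequence of parameters, and solve (4.1) with one Brownian motion. By the Yamada–Watanabe stability theorem, the solutions converge locally uniformly in probability. By (4.2) and Lemma 4.1(ii), each $\varphi(y)$ converges in probability. Convexity upgrades this to locally uniform convergence of $\varphi$ and $\varphi'$.

For continuous $f$, induction on $n$ now shows that $m_{n-1}^{0,0}(f^u)$ converges in probability. These variables are bounded in $L^2$ by (4.4), so we may pass to the limit in (4.3). ∎

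### 4.3 A martingale criterion

**Lemma 4.3.** *Let $F_n(w,v;u_1,\dots,u_n)$ be continuous functions with $F_1=G_1$. Suppose the following hold for $n\ge2$.*

(a) *The process $\prod_jg_t'(u_j)^\alpha\,F_n(W_t,V_t;g_t(u_1),\dots,g_t(u_n))$ is a $\mathbb P$-local martingale until $u_1$ is swallowed.*

(b) *For some $\varepsilon>0$, with $u_0=v$,*
$$|F_n|\le C\Big(\frac{u_1-v}{u_1-w}\Big)^\varepsilon\prod_{j=1}^n(u_j-u_{j-1})^{-\alpha}.$$

(c) *If $u_1-w\to0$ and $u_j-w\to y_j$ with $0<y_2<\dots<y_n$, then*
$$F_n=G_1(w,v;u_1)\,F_{n-1}(0,0;y_2,\dots,y_n)+o\big((u_1-v)^{-\alpha}\big).$$

*Then $F_n$ is the density of $m_n^{w,v}$ for every $n$.*

*Proof.* We may assume $\varepsilon<\beta$. Fix $u_1=u$ and disjoint intervals $I_j=[x_j,x_j']$, $j\ge2$, lying in increasing order to the right of $u$. Let $H_s$ be the process in (a), divided by the local martingale in (F1), and integrated over $u_j\in I_j$.

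Convexity gives $g_t(u_j)-g_t(u_{j-1})\ge\delta(g_t(u_j)-g_t(u))$. So the integrand is bounded as long as $J$ and $g_t(x_2)-g_t(u)$ are bounded below, and $H$ is a $\mathbb P^u$-local martingale. Since $\alpha<1$, Hölder's inequality gives
$$\int_{I_j}\Big(\frac{g_t'(y)}{g_t(y)-g_t(u)}\Big)^\alpha dy\le C\Big(\log\frac{g_t(x_j')-g_t(u)}{g_t(x_j)-g_t(u)}\Big)^\alpha\le C\big(1+\Lambda(x_j)\big).$$
By (b), it follows that
$$|H_s|\le CJ_s^{\varepsilon-\beta}\prod_{j\ge 2}\big(1+\Lambda(x_j)\big).$$
Lemma 4.1 shows that $H$ is a true martingale, bounded in $L^p$ for some $p>1$.

The variables $1/J_s$ are tight. So (c) shows that, in probability,
$$H_s\to\int_{I_2\times\dots\times I_n}\prod_{j\ge2}\varphi'(u_j)^\alpha\,F_{n-1}\big(0,0;\varphi(u_2),\dots,\varphi(u_n)\big)\,du_2\cdots du_n .$$
Take expectations, and apply (4.3) and induction on $n$. ∎

## 5 Dotsenko–Fateev Integrals

In this section $\kappa$ is irrational, and $b=4N-\kappa M$ with integers $N\ge1$ and $M\ge0$.

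### 5.1 The construction

Take marked points $y_0<\dots<y_r$ with complex charges $a_0,\dots,a_r$. Each gap $(y_{j-1},y_j)$, of length $\ell_j$, is either empty or *screened*. A screened gap carries the following integration variables:

- $N$ variables $t$ of charge $-4$, on distinct upward vertical lines through the middle third of the gap;
- $M$ variables $s$ of charge $\kappa$, on circular arcs in $\mathbb H$ from $y_{j-1}$ to $y_j$, meeting $\mathbb R$ at distinct angles in $(0,\pi/4)$.

The contours are the same in every screened gap up to similarity. The integrand is
$$\mathcal I=\prod(z'-z)^{aa'/2\kappa},$$
where the product is over all pairs of marked points or variables $z,z'$, with charges $a,a'$.

A pair $(t,s)$ contributes $(t-s)^{-2}$. For two $s$-variables in one gap, $z'$ is the one on the higher arc, and $\arg(z'-z)\in(-\frac\pi2,\frac{3\pi}2)$. In any other pair, $z'$ is the one on the right and the branch is principal.

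The contours of $t$ and $s$ may cross. At a crossing we interpret $(t-s)^{-2}$ as the distribution
$$-\nabla\frac1{t-s},\qquad \nabla=\frac{\kappa\,\partial_t+4\,\partial_s}{\kappa-4}.\tag{5.1}$$
Here $1/(t-s)$ is locally integrable on the product of the contours. Equivalently, we take $\frac\kappa{\kappa-4}$ times the iterated integral with $t$ integrated first, minus $\frac4{\kappa-4}$ times the other iterated integral. Simultaneous crossings involve disjoint pairs of variables, so the product of these distributions is defined.

Let $c_M=\prod_{j=1}^M\frac{1-e^{\mathrm i\pi\kappa j/2}}{1-e^{\mathrm i\pi\kappa/2}}\ne0$. We define $\Psi$ as the integral of $\mathcal I$, divided by $c_M$ for each screened gap. When there are no crossings, $M$ arcs normalized in this way can be flattened to $M$ ordered variables on the gap.

We will allow *insertions*, meaning polynomial factors in the power sums $\sum_za_zz^i$, $i\in\mathbb Z\setminus\{0\}$. The sums run over all charges not at $0$.

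**Lemma 5.1.** *With or without insertions, the integral is unchanged by deformations of the contours that fix their ends, avoid the marked points, keep contours of the same kind disjoint, and keep the crossings transversal. If $f$ is holomorphic along the contours, the integral of $\sum_z\partial_z(f(z)\mathcal I)$, summed over the variables, has contributions only from the ends of the contours.*

*Proof.* Near a crossing write the integrand as $H(t,s)(t-s)^{-2}$. Each other charge enters $H$ through a factor $(t-z)^{-2a/\kappa}(s-z)^{a/2}$, and $t,s$ enter the insertions through $-4t^i+\kappa s^i$. Hence $\nabla H=0$ on $\{t=s\}$. The integrand is therefore $-\nabla(H/(t-s))$ plus a holomorphic function. The first part integrates to boundary terms away from the crossing. Cauchy's theorem now gives the first claim.

The description by iterated integrals shows that (5.1) is preserved by a holomorphic change of coordinate. For the second claim, move all contours by the flow of $f$, change variables, and differentiate in the flow time. ∎

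For a set $I$ of consecutive marked points, let $A_I$ be the sum of their charges, minus $b$ for each screened gap inside $I$. We assume:

**(H)** $\operatorname{Re}A_I>(-2)\vee(\frac\kappa2-4)$ whenever $I$ contains an endpoint of a screened gap.

Since $h(a+x)-h(a)=x(2a+4-\kappa+x)/4\kappa$, this implies
$$\operatorname{Re}\big(h(A_I+4k+\kappa m)-h(A_I)\big)\ge\delta(k+m),\qquad k,m\in\mathbb Z_{\ge0}.\tag{5.2}$$
Close the gaps in order of increasing length. Suppose that closing gap $j$ merges the clusters $I_j^-$ and $I_j^+$ into $I_j$. Define
$$B=\prod_j\ell_j^{\operatorname{Re}\left(h(A_{I_j})-h(A_{I_j^-})-h(A_{I_j^+})\right)}.$$

**Lemma 5.2.** *Assume (H).*

(i) *The integral converges, and $|\Psi|\le CB$ uniformly in the marked points.*

(ii) *Suppose $\operatorname{diam}I$ is at most $\varepsilon$ times the length of each gap adjacent to $I$. Then*
$$\Psi=\Psi_I\,\Psi_{/I}+O(\varepsilon^{\delta'}B)$$
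*for some $\delta'>0$. Here $\Psi_I$ is the integral for $I$ alone, and $\Psi_{/I}$ is the integral with $I$ replaced by one point of charge $A_I$.*

*Proof.* Give each variable of gap $j$ a height and an anchor. For $t$, the height is $H=\ell_j\vee|\operatorname{Im}t|$ and the anchor is $y_j$. For $s$, the anchor is the nearer endpoint and $H$ is the distance to it. A marked point is its own anchor and has height $0$.

Let $\operatorname{d}(z,z')$ be the maximum of the two heights and of the gap lengths between the two anchors. Always $|z-z'|\le C\operatorname{d}(z,z')$. The reverse inequality also holds, except near a crossing and for two variables of the same kind. The latter pairs have positive exponents.

At a crossing in gap $j$, all other charges are at distance at least a constant times $\ell_j$. Cauchy's estimates then bound (5.1) by the same majorant. So it suffices to integrate $\prod\operatorname{d}(z,z')^{\operatorname{Re}(aa')/2\kappa}$.

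At scale $x>0$, group the marked points into clusters $I$ by closing the gaps of length at most $x$. Let $Q_I(x)$ be the total charge of $I$ and of the variables of height at most $x$ anchored in $I$. Use
$$\log y=\int_0^\infty(\mathbf 1_{x\ge1}-\mathbf 1_{x\ge y})\frac{dx}x,\qquad h(a+a')=h(a)+h(a')+\frac{aa'}{2\kappa},\qquad h(-4)=h(\kappa)=1.$$
These identities give
$$\prod\operatorname{d}(z,z')^{\operatorname{Re}\frac{aa'}{2\kappa}}\prod_{\text{variables}}H(z)=B\exp\Big(-\int_0^\infty\sum_I\operatorname{Re}\big(h(Q_I(x))-h(A_I)\big)\frac{dx}x\Big).$$

By the choice of contours, $Q_I(x)=A_I+4k+\kappa m$ with $k,m\ge0$. Here $k$ counts the $t$-variables that have left the cluster, and $m$ counts the $s$-variables that have entered it. A variable of gap $j$ is counted exactly when $x$ lies between $H(z)$ and $\ell_j$. By (5.2), the majorant is at most
$$B\prod_ze^{-\delta|\log(H(z)/\ell_j)|}\,\frac{|dz|}{H(z)}.$$
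This proves (i).

For (ii), let $\ell$ be the shorter adjacent gap length. Discard the configurations in which a variable of $I$ has height above $\varepsilon^{2/3}\ell$, or a variable of an adjacent gap has height below $\varepsilon^{1/3}\ell$. By the last bound, this costs $O(\varepsilon^{\delta/3}B)$ on each side of the claimed identity. On the remaining configurations, the integrand factorizes with relative error $O(\varepsilon^{1/3})$. Cauchy's estimates again cover the crossings. ∎

The same bound shows that $\Psi$ is holomorphic in the charges and real analytic in the marked points. It also allows us to bend the ends of the $t$-contours to the left, so that they become nested keyholes.

### 5.2 Separation of scales

Now let $y_0=0$ have a **nonreal** charge $a$, and let the other marked points have positive charges. We use contours that are rays from $0$ near $0$ and near $\infty$. We allow insertions. We also allow ordered $t$-variables on $(-\infty,0)$, whose factors with each other and with marked points are taken in absolute value before being raised to their powers.

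Such integrals may diverge at $0$ or $\infty$, and we define their finite parts as follows. In an annular region without marked points, order the variables by modulus, and call a spacing $x$ between consecutive log-moduli *long* if $x>1$. Let $Q$ be the total charge inside that spacing. In logarithmic coordinates, the integrand depends on $x$ through $e^{-h(Q)x}$ times a convergent Laurent series in $e^{-x}$ with finitely many negative powers. Near $0$ or $\infty$, we subtract from $h(Q)$ its value at that end.

Two different spacings in one region have charges differing by $\kappa m-4k\ne0$. Hence
$$h(Q)-h(Q')=\frac{(Q-Q')(Q+Q'+4-\kappa)}{4\kappa}\notin\mathbb R .\tag{5.3}$$
So near $0$ and $\infty$ we may integrate the long spacings term by term, by the rule $\int_1^\infty e^{-\nu x}dx=e^{-\nu}/\nu$.

Equivalently, multiply the integrand by $\prod_z\chi(|z|)^\varepsilon$ and continue analytically from large $\varepsilon$ to $0$. Here $\chi>0$ is smooth, and equals $|z|$ near $0$, $1/|z|$ near $\infty$, and $1$ on a large annulus. Terms containing a derivative of $\chi^\varepsilon$ carry a factor $\varepsilon$, and by (5.3) there is no pole at $\varepsilon=0$. Thus finite parts have no boundary terms at $0$ or $\infty$, and rays may be rotated.

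**Lemma 5.3.** *Suppose that a sufficiently wide annulus centered at $0$ contains no marked point or crossing, and meets the contours along rays. Then the integral is the absolutely convergent sum obtained as follows.*

1. *Declare each variable inner or outer, in all possible ways.*
2. *Expand the factors joining an inner charge $z$ to an outer charge $z'$ in powers of $z/z'$.*
3. *Prolong the inner contours radially to $\infty$ and the outer contours radially to $0$, and take finite parts term by term.*

*Proof.* Fix the order of the variables lying in the annulus, the set of long spacings, and the values of the short spacings. There is at least one long spacing. Subtract $1$ from each long spacing; the results range over a simplex $\sum x_i=L$. Expand the integrand, and apply
$$\int_{\sum x_i=L}e^{-\sum\nu_ix_i}\,dx=\sum_ie^{-\nu_iL}\prod_{j\ne i}\frac1{\nu_j-\nu_i}.$$
By (5.3) the denominators are bounded away from zero, so the expansion converges absolutely.

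The $i$-th term is what one obtains by eliminating $x_i$ and taking the finite part of the integral over all $x_j>0$, $j\ne i$. It thus treats the variables inside the $i$-th spacing as inner, and the others as outer. Summing over the orders and the sets of long spacings gives each pair of an inner and an outer configuration exactly once. ∎

**Lemma 5.4.** *Suppose that $k$ ordered $t$-variables lie on $(-\infty,0)$, and that the innermost keyhole separates $0$ from $y_1$. This keyhole may be replaced by one more ordered variable on $(-\infty,0)$, at the cost of the factor*
$$\mathrm i\,[2a-4k]_\kappa\,[4k+4]_\kappa\big/[4]_\kappa .$$

*Proof.* Let the keyhole consist of two rays and a circular arc of small radius $R$. By Lemma 5.1, the integral does not depend on $R$. Apply Lemma 5.3 just outside this arc. Terms with a nonempty inner set are multiples of nonreal powers of $R$, by (5.3), and so they cancel. What remains is the finite part over the two rays.

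Rotate the rays onto the negative axis. If $j$ variables lie between the new one and $0$, the two sides together give the factor $\mathrm i[2a-8j]_\kappa$. Sum over $0\le j\le k$. ∎

### 5.3 The three-point integral

Put the charge $a\notin\mathbb R$ at $0$ and the charge $a'>0$ at $1$. Take $p$ ordered $t$-variables on $(-\infty,0)$, $m_1$ ordered $s$-variables on $(0,1)$, and $m_2$ ordered $s$-variables on $(1,\infty)$. Let $I_{p,m_1,m_2}(a,a')$ be the finite part of the integral of $\prod|z-z'|^{a_za_{z'}/2\kappa}$.

The next lemma is a version of the formula of [DF]. We prove it by inserting a degenerate field, as in Teschner's method [T]. Write
$$m=m_1+m_2,\qquad Q=a+a'-4p+\kappa m,\qquad \{m\}!=\prod_{j=1}^m[\kappa j]_4 .$$

**Lemma 5.5.** *With $\theta_1=\sqrt{2\pi\kappa}/\gamma_\kappa(4)$ and $\theta_2=\sqrt{8\pi}/\gamma_4(\kappa)$,*
$$I_{p,m_1,m_2}(a,a')=\frac{(-1)^{pm+m_2}\,\theta_1^p\,\theta_2^m\ \Omega(a,a',Q)\ \prod_{j=m_1}^{m-1}[2a+\kappa j]_4}{\{m_1\}!\,\{m_2\}!\ \prod_{j=0}^{p-1}[2a-4j]_\kappa\ \prod_{j=2}^{m_2+1}[2Q-\kappa j]_4}.$$

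*Proof.* By analyticity we may take $a'$ large. For $p=m_2=0$, this is Selberg's formula rewritten with (2.1).

Still with $p=0$, integrate one more $s$-variable along the upper side of $\mathbb R$, and along the lower side. Both integrals vanish. Subtracting them eliminates the negative axis and gives
$$[2a+\kappa m_1]_4[\kappa(m_1+1)]_4\,I_{0,m_1+1,m_2}+[2a+2a'+\kappa(2m_1+m_2)]_4[\kappa(m_2+1)]_4\,I_{0,m_1,m_2+1}=0 .$$
This proves the case $p=0$.

For $p\ge1$, place the charge $a'-2$ at $1$ and a charge $2$ at $x\in(0,1)$. The latter interacts with each $s$ through the polynomial factor $s-x$. Call the resulting integral $f(x)$. For any marked point $x$ of charge $2$, direct differentiation gives
$$\Big(\frac\kappa2\partial_x^2+\sum_{y\ne x}\Big(\frac{2\,\partial_y}{y-x}-\frac{2h(a_y)}{(y-x)^2}\Big)\Big)\mathcal I=-\sum_z\partial_z\frac{2\,\mathcal I}{z-x},\tag{5.4}$$
where $y$ runs over marked points and $z$ over variables. Hence $f$ solves a hypergeometric equation. No contour is pinched as $x\to1$, so
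$$f(x)=(-1)^{m_1}I_{p,m_1,m_2}(a,a')\ x^{\frac a\kappa}(1-x)^{\frac{a'-2}\kappa}\ {}_2F_1\Big(E_1,E_2;\frac{2a'}\kappa;1-x\Big),$$
with $\kappa E_1=a+a'-Q$ and $\kappa E_2=a+a'+Q+4-\kappa$.

By Lemma 5.3, the term $x^{(\kappa-4-a)/\kappa}$ of $f$ at $0$ arises when exactly one $t$-variable and no $s$-variable is inner. Its coefficient is
$$\frac{\Gamma(1-\frac{2a}\kappa)\,\Gamma(\frac{2a+4-\kappa}\kappa)}{\Gamma(\frac4\kappa)}\ I_{p-1,m_1,m_2}(a-2,a'-2).$$
Comparison with Gauss's connection formula yields
$$\frac{I_{p,m_1,m_2}(a,a')}{I_{p-1,m_1,m_2}(a-2,a'-2)}=(-1)^{m_1}\frac{\Gamma(E_1)\,\Gamma(E_2)\,\Gamma(1-\frac{2a}\kappa)}{\Gamma(\frac4\kappa)\,\Gamma(\frac{2a'}\kappa)} .$$
By (2.1), the claimed expression satisfies the same recursion. ∎

### 5.4 Expansion in conformal blocks

Define the nonzero constant
$$K=(-1)^{NM}\,\frac{\theta_2^M}{\{M\}!}\,\prod_{j=1}^N\frac{\mathrm i\,\theta_1[4j]_\kappa}{[4]_\kappa}.$$

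**Proposition 5.6.** *Let $\rho'$ be nonreal and near $0$ or $\rho+2$.*

(i) *For the points $0,u_1,\dots,u_n$ with charges $A,b,\dots,b$ and all gaps screened, $\Psi=K^nS_n$.*

(ii) *For the points $0,u_0,\dots,u_n$ with charges $\rho',\frac b2,b,\dots,b$ and all gaps but the first screened, $\Psi=K^nS_n^*$.*

*Proof.* Say that an integral is *in state* $e=(k,l)$ if it has charge $Q_e$ at $0$, has $k$ ordered $t$-variables on $(-\infty,0)$, and has $N$ keyholes and $M-l$ normalized arcs in its first gap. The integral in (i) is in state $(0,0)$.

Start from state $e$, with any insertion at $0$. Apply Lemma 5.4 $N$ times. Then apply Lemma 5.3 between the first two positive marked points. Suppose that $k'$ of the variables on the negative axis are outer, and that $l'$ of the $s$-variables of the second gap are inner. The phases of the different choices of these $l'$ variables add up to the Gaussian binomial $c_M/(c_{l'}c_{M-l'})$, so both parts are correctly normalized. The outer integral is in state $e'=(k',l')$. The inner integral has no crossings, and its arcs can be flattened.

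We now use the usual free field description (see [F]). The inner integrals with insertions are the matrix elements of a screened vertex operator between the Fock modules of charges $Q_e$ and $Q_{e'}$. The expansion in Lemma 5.3 is the sum over dual bases of the latter module.

The commutator of a Virasoro generator with the screening currents is a total derivative, whose finite part vanishes. So the operator is a primary field of weight $h(b)$. Fock modules of nonreal charge are irreducible Verma modules. The operator is therefore the normalized field $\Phi$ of Section 2.3, multiplied by its leading coefficient
$$V(e,e')=I_{p,M-l,l'}(Q_e,b)\prod_{j=k}^{k+N-1}\frac{\mathrm i\,[2Q_e-4j]_\kappa[4j+4]_\kappa}{[4]_\kappa},\qquad p=N+k-k'.$$

We have $[x+4N]_\kappa=(-1)^M[x+b]_\kappa$, $[x+\kappa M]_4=(-1)^N[x-b]_4$ and $2A-b=2\rho'$. These relations give
$$\frac{\prod_{j=k}^{k+N-1}[2Q_e-4j]_\kappa}{\prod_{j=0}^{p-1}[2Q_e-4j]_\kappa}=(-1)^{Mk'}\frac{\prod_{i=1}^{k'}[2\rho'+4(k+i)]_\kappa}{\prod_{i=1}^k[2A+4(k+i)]_\kappa},\qquad \prod_{j=1}^N\frac{[4(k+j)]_\kappa}{[4j]_\kappa}=(-1)^{Mk}\prod_{i=1}^k\frac{[b+4i]_\kappa}{[4i]_\kappa},$$
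$$\frac{\{M\}!}{\{M-l\}!}\prod_{j=M-l}^{M-l+l'-1}[2Q_e+\kappa j]_4=(-1)^{N(l+l')+l}\prod_{i=0}^{l-1}[b+\kappa i]_4\prod_{i=0}^{l'-1}[2\rho'+\kappa(l+i)]_4 .$$
Substituting them into Lemma 5.5, we obtain
$$V(e,e')=K\,\Omega(Q_e,b,Q_{e'})\,T(e,e')\,U(e)\,\frac{\zeta(e')}{\zeta(e)},\qquad \zeta(e)=\frac{\theta_1^{-k}(-\theta_2)^l}{\{l\}!\,\prod_{i=0}^{l-1}[2A+\kappa(l-1+i)]_4}.$$

Repeat this step at each marked point. The last state is $(0,0)$, so the factors $\zeta$ cancel along the chain. The states that occur satisfy $l\le M$ and $k'\le k+N$. All other terms of (3.1) vanish: $U(e)=0$ if $l>M$, and for $l\le M$ and $k'>k+N$ the factor $D(4+Q_e+b-Q_{e'})$ is zero.

Thus $\Psi$ and $K^nS_n$ have the same successive expansions in $u_1,u_2,\dots$. The finitely many blocks converge by the proof of Lemma 3.4, whose bound on $Z_{\boldsymbol\lambda}$ uses only $A\in\mathcal D$. At each stage, the coefficients on both sides are real analytic in the remaining points. Downward induction on the stage gives equality everywhere.

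For (ii) there is one additional first step. It leads to the state $e'=(0,l')$ with coefficient
$$I_{0,0,l'}(\rho',\tfrac b2)=\Omega(\rho',\tfrac b2,Q_{e'})\,T((0,0),e')\,\zeta(e').$$
This factor $\Omega$ vanishes when $k'\ge1$, as required. ∎

**Lemma 5.7.** *For the points $0,u_1,\dots,u_n$, $n\ge1$, with charges $\rho,b,\dots,b$ and all gaps screened, $\Psi=0$.*

*Proof.* For fixed $N$ and $M$, the integral is continuous in $\kappa$, so we may assume that $\kappa$ is transcendental. Replace the charge $\rho$ by a nearby nonreal $a$, and apply Lemma 5.4 $N$ times. The last application gives the factor $[2a-4N+4]_\kappa$, which tends to $[-\kappa M]_\kappa=0$ as $a\to\rho$.

It remains to check that the finite part stays bounded. At $\infty$ this follows from (5.2). At $0$, the denominators tend to nonnegative integers plus
$$h(\rho-4k+\kappa m)-h(\rho)=\frac{(\kappa m-4k)\big(4(N-k)+\kappa(m-M-1)\big)}{4\kappa},$$
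where $0\le k\le N$, $0\le m\le M$ and $(k,m)\ne(0,0)$. This number is irrational unless $(k,m)=(N,0)$, in which case it is positive. So no denominator vanishes. ∎

## 6 Proofs of the Main Theorems

### 6.1 A dense set of parameters

Let $\kappa$ be irrational and $b=4N-\kappa M$. Let $\Psi_n$ be the integral for the points $x<w<v<u_1<\dots<u_n$ with charges $\rho',2,\rho,b,\dots,b$, where the last $n$ gaps are screened. For $\rho'\in\{0,\rho+2\}$, condition (H) holds, because the relevant values of $A_I$ are $\rho$, $\rho+2$, $A$ and $b$. Put
$$F_n^{\rho'}(x,w,v;u)=\frac{\Psi_n}{(K\Omega_*)^n\,\Psi_0}.$$
This function is translation invariant and homogeneous of degree $-n\alpha$. It is smooth up to $w=v$, since $w$ interacts with each $s$ through $s-w$. For $\rho'=0$ it does not depend on $x$.

**Theorem 6.1.** *For these parameters, $m_n^{w,v}$ has density $F_n^0(w,v;u)$. Moreover, with $\psi(y)=1/(u_{n+1}-y)$, the density of $m_{n+1}^{w,v}$ also equals*
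$$G_1(w,v;u_{n+1})\prod_{j=1}^n\psi'(u_j)^\alpha\ F_n^{\rho+2}\big(0,\psi(w),\psi(v);\psi(u_1),\dots,\psi(u_n)\big).\tag{6.1}$$

*Proof.* We verify the hypotheses of Lemma 4.3 for both families.

(a) Integrate (5.4), with $w$ as the point of charge $2$, and use Lemma 5.1. The boundary terms vanish when the charges at $v$ and the $u_j$ are large. The resulting differential equation extends to the actual charges by analyticity. By Itô's formula, $\prod g_t'(u_j)^\alpha F_n^{\rho'}$ is a local martingale for SLE$_\kappa(\rho,\rho')$. Smoothness at $w=v$ covers the times when $W=V$.

This is (a) for $F_n^0$. For (6.1), apply (F1) at $u_{n+1}$: under $\mathbb P^{u_{n+1}}$, the image of the curve under $\psi$ is an SLE$_\kappa(\rho,\rho+2)$.

We next check that $F_1^0=G_1$. By homogeneity, $F_1^0/G_1$ is a function of $J$. By (a), it is harmonic for the diffusion (4.1). Its derivative is therefore a multiple of $J^{-2(\rho+4)/\kappa}(1-J)^{-b/\kappa}$. It is smooth at $J=1$, so it is constant. Letting $\rho'\to0$ in Proposition 5.6(i) with $n=1$ shows that the constant is $1$.

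(b) For our charges, each screened gap has exponent $-h(b)=-\alpha$ in $B$. The empty gaps together contribute a quantity comparable to $\Psi_0$. So Lemma 5.2(i) gives
$$|F_n^{\rho'}|\le C\prod_j(u_j-u_{j-1})^{-\alpha},\qquad u_0=v.$$
Suppose $J=\frac{u_1-v}{u_1-w}$ is small. Then some set $I=\{v,u_1,\dots,u_j\}$ has diameter at most $CJ^{1/n}$ times each adjacent gap. Lemmas 5.2(ii) and 5.7 improve the bound by a factor $J^\varepsilon$. This is (b) for $F_n^0$.

For (6.1), use the identity
$$\prod_{j=1}^n\frac{\psi'(u_j)}{\psi(u_j)-\psi(u_{j-1})}=\frac{u_{n+1}-v}{\prod_{j=1}^{n+1}(u_j-u_{j-1})}.$$
Also, $J$ is the product of $\frac{\psi(u_1)-\psi(v)}{\psi(u_1)-\psi(w)}$ and $\frac{u_{n+1}-v}{u_{n+1}-w}$. We have gained a positive power of the first factor, and $G_1$ supplies a positive power of the second.

(c) Apply Lemma 5.2(ii) to $I=\{w,v,u_1\}$. The inner factor is $F_1^0=G_1$. The outer factor is $F_{n-1}^{\rho'}$ at $w=v$, since $A_I=\rho+2$. This gives (c) for $F^0_n$. It also gives (c) for (6.1), because $\psi$ is asymptotically affine on $I$. ∎

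### 6.2 Passing to the limit

*Proof of Theorem 3.1.* Genericity implies that $A\in\mathcal D(c_0,\vartheta)$ for some $c_0,\vartheta$, for both values of $\rho'$. So convergence and analyticity follow from Lemma 3.4.

Choose $\rho_\nu\to\rho$ with $2\rho_\nu+4=4N_\nu-\kappa M_\nu$. Let $\rho_\nu'$ be $0$ or $\rho_\nu+2$, according to the case. Proposition 5.6 does not apply at these real values of $\rho'$, and we reach them by the maximum principle.

The set $\mathcal D'=\mathcal D(c_0/2,\vartheta+3)$ contains real numbers $A_-<A<A_+$ arbitrarily close to $A$. Indeed, an excluded interval within distance $\varepsilon$ of $A$ has $1+|i|+|j|\ge(c_0/4\varepsilon)^{1/\vartheta}$, and the total length of these intervals is $o(\varepsilon)$. The circle with diameter $[A_-,A_+]$ lies in $\mathcal D'$, since a point of it nearest to any given real number is $A_-$ or $A_+$.

Let $\Psi^\nu$ be the integral of Proposition 5.6(i) if $\rho'=0$, and that of Proposition 5.6(ii) if $\rho'=\rho+2$. Write $S$ for the corresponding series. Varying the charge at $0$, regard $K_\nu^{-n}\Psi^\nu$ as a holomorphic function of the total charge $A'$ in the disc.

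On the circle, this function equals $S$ with parameters $(\rho_\nu,A')$. For the two real points of the circle, this follows by continuity. Hence, for large $\nu$, at the point $A'=\rho_\nu+2+\rho_\nu'$ we have
$$\big|K_\nu^{-n}\Psi^\nu-S(\rho,A)\big|\le\max_{A'\text{ on the circle}}\big|S(\rho_\nu,A')-S(\rho,A)\big| .$$
By Lemma 3.4, the right side tends to $0$ when first $\nu\to\infty$ and then the circle shrinks. The convergence is locally uniform in the marked points.

For $\rho'=0$, Theorem 6.1 and Lemma 4.2 now show that $m_n^{0,0}$ has density $\Omega_*^{-n}S_n$.

For $\rho'=\rho+2$, we pass to the limit in (6.1) with $w=v$ in the same way. We then disintegrate in $u_{n+1}$ using (F1), and apply $\psi$. This determines the Green's function of the SLE$_\kappa(\rho,\rho+2)$ from $u_0>0$ to $\infty$ with force points $u_0^+,0$. It is
$$\Omega_*^{-n}\,u_0^{-\rho'b/4\kappa}\,S_n^*(u_0,u_1,\dots,u_n).\tag{6.2}$$
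This holds first for almost every $u_0$, and then for every $u_0$ by scaling. Since $\Omega(\rho',\frac b2,A)=1$, Lemma 3.4 shows that (6.2) tends to $\Omega_*^{-n}S_n(u)$ locally uniformly as $u_0\to0$.

Finally, let $\eta$ start from $0$ with force points $0^+,0^-$, and let $f\ge0$ be continuous with compact support in $\{0<u_1<\dots<u_n\}$. Let $\tau_r$ be the first time after $r$ at which $W=V$. Then $\tau_r\downarrow0$ as $r\downarrow0$. The left force point is not at $W_{\tau_r}$, because $\rho+2>\frac\kappa2-2$.

Let $E_r$ be the event that the hull at time $\tau_r$ lies in $\{|z|<\varepsilon\}$. By the domain Markov property and (6.2), on $E_r$ we have
$$\mathbb E\Big[\int f\,d\mathcal M^{\otimes n}\,\Big|\,\mathcal F_{\tau_r}\Big]=\Omega_*^{-n}\int f\,S_n\,du+o_\varepsilon(1),$$
with a deterministic error bound independent of $r$. The events $E_r$ increase to an event of probability one as $r\downarrow0$. Apply monotone convergence, and then let $\varepsilon\to0$. ∎
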